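\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{hypothesis}{Hypothesis}
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\cA}{\mathcal A}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cP}{\mathcal P}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title[A sharp sum rule for the speeds of vortex rings]{A sharp sum rule for the speeds of vortex rings with application to the scattering of axisymmetric flows}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider three dimensional axisymmetric flows without swirl whose initial vorticity is non negative and compactly supported, of arbitrary size and shape. We first prove that, for all large times, the whole kinetic energy travels along the axis at linear speed. More precisely, the harmonic mean of $z/t$ with respect to the energy is asymptotically at least $E/(2I)$, where $E$ is the energy and $I$ the impulse. The constant is optimal. The underlying estimate holds for the Euler equations and, uniformly in the viscosity, for the Navier-Stokes equations. We then deduce that every sequence of times $1\ll t_n\ll1/\nu$ has a subsequence along which the flow splits in $L^2$, without radiation, into vortices whose energies $E_j$ and speeds $c_j>0$ satisfy $\sum E_j=E$ and $\sum E_j/c_j\le 2I$.
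\end{abstract}

\maketitle

\section{Introduction}

This paper deals with the large time behavior of the solutions of
\begin{equation}\label{NS}
\partial_t u+u\cdot\nabla u+\nabla\varpi=\nu\Delta u,\qquad \operatorname{div}u=0,\qquad (t,X)\in\R_+\times\R^3,
\end{equation}
that are axisymmetric without swirl, that is $u=u_r(t,r,z)e_r+u_z(t,r,z)e_z$. The viscosity $\nu\ge0$ may vanish. We write $x=(r,z)$ and $dx=dr\,dz$ on the half-plane $\Pi=\{r>0\}$. The vorticity $\omega=\partial_zu_r-\partial_ru_z$ solves
\begin{equation}\label{vort}
\partial_t\omega+\partial_r(u_r\omega)+\partial_z(u_z\omega)=\nu L\omega,
\qquad L=\partial_r^2+\frac1r\partial_r-\frac1{r^2}+\partial_z^2 ,
\end{equation}
and remains non negative if it is initially so. When $\nu=0$, the circulation, the impulse and the energy
\begin{equation}\label{inv}
\Gamma=\int_\Pi\omega\,dx,\qquad I=\pi\int_\Pi r^2\omega\,dx,\qquad E=\frac12\int_{\R^3}|u|^2\,dX
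\end{equation}
are conserved.

The solitary waves of this model are the steady vortex rings, such as Hill's vortex and the thin rings of Fraenkel \cite{F}. The dynamics close to them has been much studied. Choi \cite{C} proved the orbital stability of Hill's vortex. Guo, Jeong and Zhao \cite{GJZ} followed a single concentrated ring for all times, and Garc\'ia, Hassainia and Hmidi \cite{GHH} constructed rings that leapfrog periodically. Thin viscous rings are described by Gallay and \v Sver\'ak in \cite{GS2}. For general non negative data, the velocity is uniformly bounded \cite{FS} and the support spreads slowly in the radial direction \cite{MaMa}. There is also a classical formula, going back to Helmholtz and Lamb (see \cite{S}), for the speed of the center of the impulse.

One expects a general flow to scatter into rings that leave along the axis. This question was studied by Iftimie, Lopes Filho and Nussenzveig Lopes \cite{ILL} for the two dimensional analogue of \eqref{vort} in a half-plane, where the center of vorticity is known to move at linear speed \cite{ISG}. They proved that \emph{if} the vorticity has a limit at the scale $x\sim t$, then this limit is a discrete sum of Dirac masses.

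We address the unconditional problem in three dimensions. Can a part of the energy of a non negative vorticity stay behind, or travel at sublinear speed, along some sequence of times? If not, how slow can the energy be? The motion of a center does not answer these questions, since it may be produced by a small part of the flow. We show that the answer to the first one is negative, and we answer the second one with an optimal constant.

The proof starts from an almost monotonicity property of the impulse: at large scales, its flux is at least one half of the energy density. Alone, this only controls time averages of the energy that is left behind, because we know no sign for the flux of the energy. The main point is that this sign appears in the limit at the scale $z\sim t$. There the energy and its flux are singular measures, and Alberti's rank one theorem \cite{A} forces the energy to be transported with the same velocity as the impulse. A convexity argument then gives the sharp bound.

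The combination of almost monotone localized conservation laws with the study of an asymptotic object is due to Martel and Merle \cite{MM}. Molinet \cite{M} used it for the Camassa-Holm equation in a situation where the asymptotic object has a sign that the solution does not have. For that equation he also proved that, when the momentum density is non negative, the energy at the left of any fixed point tends to zero.

\subsection{Statement of the results}

We work under the following assumption, which contains no smallness or concentration condition.

\begin{hypothesis}\label{hyp}
The function $\omega_0$ is non negative, is not identically zero, has bounded support, and $M=\|\omega_0/r\|_{L^\infty(\Pi)}$ is finite.
\end{hypothesis}

From now on $\Gamma$, $I$ and $E$ are the values of \eqref{inv} at $t=0$, and $u^\nu$ is the solution of \eqref{NS} with initial vorticity $\omega_0$ (see Proposition \ref{wp}). We set $z_+=\max(z,0)$.

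\begin{theorem}\label{main}
Let $\omega_0$ satisfy Hypothesis \ref{hyp}. Then, for every $\eps>0$,
\begin{equation}\label{rule}
\limsup_{t\to+\infty}\ \sup_{\nu\ge0}\ \frac12\int_{\R^3}\frac{|u^\nu(t,X)|^2}{\eps+z_+/t}\,dX\le 2I .
\end{equation}
The constant $2$ cannot be replaced by a smaller one, even if only $\nu=0$ is considered.
\end{theorem}

Note that the right-hand side depends neither on $\eps$ nor on $M$, $\Gamma$ or $E$. As a first consequence, the fluid comes to rest behind any sublinear curve.

\begin{corollary}\label{wake}
Under Hypothesis \ref{hyp}, for every $c>0$,
\begin{equation}\label{cheb}
\limsup_{t\to+\infty}\ \sup_{\nu\ge0}\ \frac12\int_{\{z<ct\}}|u^\nu(t)|^2\,dX\le 2cI .
\end{equation}
Moreover, if $\zeta(t)=o(t)$, then $\|u^\nu(t)\|_{(L^2\cap L^\infty)(z<\zeta(t))}\to0$ as $t\to+\infty$, uniformly in $\nu\ge0$.
\end{corollary}

Our second result describes how the energy is carried. It applies to the Euler equations, with $\nu_n=0$, and to the Navier-Stokes equations on the whole range $1\ll t\ll1/\nu$.

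\begin{theorem}\label{scat}
Let $\omega_0$ satisfy Hypothesis \ref{hyp}, and let $t_n\to+\infty$ and $\nu_n\ge0$ be such that $\nu_nt_n\to0$. Up to a subsequence, there exist a finite or countable family $(U_j)$ of non zero axisymmetric fields of $L^2(\R^3)$, without swirl and with non negative vorticity, and real numbers $z_j^n$, such that
\[
|z_i^n-z_j^n|\to+\infty\quad(i\ne j),\qquad z_j^n/t_n\to c_j\in\,]0,+\infty[\,,
\]
and
\begin{equation}\label{dec}
\lim_{N\to+\infty}\ \limsup_{n\to+\infty}\ \Bigl\|u^{\nu_n}(t_n)-\sum_{j\le N}U_j(\cdot-z_j^ne_z)\Bigr\|_{L^2(\R^3)}=0 .
\end{equation}
The energies $E_j=\frac12\|U_j\|_{L^2}^2$ satisfy
\begin{equation}\label{sum}
\sum_jE_j=E\qquad\text{and}\qquad\sum_j\frac{E_j}{c_j}\le2I .
\end{equation}
\end{theorem}

\begin{remark}
This is not a resolution into steady rings. We do not claim that the $U_j$ are steady, and the solutions of \cite{GHH} indicate that they need not be. Nor do we prove that the $c_j$ are independent of the subsequence. The decomposition \eqref{dec} itself comes from the concentration-compactness method of Lions \cite{L}. The new information is the positivity of all the speeds and the inequality in \eqref{sum}.
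\end{remark}

Section 2 collects the known facts on the Cauchy problem and some estimates on the Biot-Savart law. In Section 3 we localize the conservation of the impulse and of the energy. Section 4, which is the core of the paper, studies the limits at the scale $z\sim t$. The results above are deduced in Section 5, except for the optimality of the constant, which is checked in the appendix.

\section{Global solutions and the Biot-Savart law}

The velocity is recovered from the vorticity through the stream function $\psi$:
\begin{equation}\label{BS}
(u_r,u_z)=\frac1r(-\partial_z\psi,\partial_r\psi),\qquad
\psi(x)=\int_\Pi G(x,x')\omega(x')\,dx',\qquad G=\sqrt{rr'}\,g(s),
\end{equation}
where $d=|x-x'|$, $s=d^2/(rr')$ and (see \cite{FS})
\[
g(s)=\frac1{2\pi}\int_0^\pi\frac{\cos\theta\,d\theta}{(s+2-2\cos\theta)^{1/2}}
=\frac1{2\pi}\int_0^\pi\frac{\sin^2\theta\,d\theta}{(s+2-2\cos\theta)^{3/2}} .
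\]
We denote this velocity by $u[\omega]$. In the variables $(r,z)$ one has $\omega=-\operatorname{div}(\nabla\psi/r)$, and
\begin{equation}\label{en}
\frac12\|u[\omega]\|^2_{L^2(\R^3)}=\pi\int_\Pi\frac{|\nabla\psi|^2}{r}\,dx=\pi\int_\Pi\psi\omega\,dx .
\end{equation}

Set $h(s)=-sg'(s)$. The second formula for $g$, together with $2-2\cos\theta\ge4\theta^2/\pi^2$, gives
\begin{equation}\label{gh}
0<g\lesssim\min(s^{-1/4},s^{-3/2}),\qquad 0\le h\le\tfrac32g,\qquad h\lesssim(1+s)^{-3/2},
\end{equation}
and shows that $g(s)\to+\infty$ as $s\to0$. Since $\nabla_xs=2(x-x')/(rr')-(s/r)e_r$, we have
\begin{equation}\label{gradG}
\nabla_xG=\sqrt{rr'}\Bigl[\Bigl(\frac g2+h\Bigr)\frac{e_r}{r}-2h\,\frac{x-x'}{d^2}\Bigr].
\end{equation}
The inequality $s\ge r/r'+r'/r-2$ implies $d/r=\sqrt{sr'/r}\le\sqrt{s(s+2)}$. Hence \eqref{gh} yields $d\,|\nabla_xG|\lesssim\sqrt{rr'}(1+s)^{-1/2}$, and in particular
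\begin{equation}\label{G1}
d\,|\nabla_xG|\lesssim\sqrt{rr'},\qquad d^2|\nabla_xG|\lesssim rr' .
\end{equation}
Using instead $g+h\lesssim s^{-3/2}$ in the first term of \eqref{gradG} and $h\lesssim s^{-1/2}$ in the second one, we get
\begin{equation}\label{G2}
\frac1r|\nabla_xG|\lesssim\frac{r'^2}{d^3}+\frac{r'}{d^2}.
\end{equation}
We will also use the inequality of Feng and \v Sver\'ak \cite{FS},
\begin{equation}\label{FS}
\|u[\omega]\|_{L^\infty}\lesssim\|\omega/r\|_{L^\infty(\Pi)}^{1/2}\,\|\omega\|_{L^1(\Pi)}^{1/4}\,\|r^2\omega\|_{L^1(\Pi)}^{1/4}.
\end{equation}

The solutions take their values in the set
\[
Y=\Bigl\{\rho\ :\ 0\le\rho\le Mr,\quad\int_\Pi\rho\le\Gamma,\quad\pi\int_\Pi r^2\rho\le I\Bigr\}.
\]
The following facts are classical. We refer to \cite{UY,D,C} for $\nu=0$ and to \cite{UY,FS,GS1} for $\nu>0$.

\begin{proposition}[Global solutions]\label{wp}
Let $\omega_0$ satisfy Hypothesis \ref{hyp} and let $\nu\ge0$. Then \eqref{NS} has a unique global finite energy solution whose vorticity is bounded locally in time. It satisfies $\omega(t)\in Y$ for all $t\ge0$.

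\noindent{\bf 1.} If $\nu=0$, the field $(u_r,u_z)$ generates a flow of homeomorphisms of $\Pi$, and $\omega(t)\,dx$ is the image of $\omega_0\,dx$ by this flow. In particular $\omega(t)$ has bounded support.

\noindent{\bf 2.} If $\nu>0$, the solution is smooth for $t>0$, its vorticity decays rapidly in space, locally uniformly in time, and
\begin{equation}\label{nash}
\|\omega(t)/r\|_{L^\infty}\lesssim\Gamma\,(\nu t)^{-3/2}.
\end{equation}
\end{proposition}

In the sequel $C$ denotes constants that depend only on $M$, $\Gamma$ and $I$.

\begin{lemma}\label{loc}
Let $\rho\in Y$, let $\psi$ be its stream function and set $w(z)=\sup_{r>0}|u[\rho](r,z)|$. Then
\begin{equation}\label{psi}
w\le C,\qquad 0\le\psi(r,z)\le\tfrac12r^2w(z),\qquad \|u[\rho]\|_{L^2(\R^3)}^2\le I\,\|u[\rho]\|_{L^\infty}.
\end{equation}
Moreover, for $R\ge1$ and $l\in\{0,2\}$,
\begin{equation}\label{wloc}
w(z)\le C\Bigl(\int_{|z'-z|<R}r'^{\,l}\rho(x')\,dx'\Bigr)^{1/4}+CR^{-2}.
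\end{equation}
\end{lemma}

\begin{proof}
The first bound in \eqref{psi} is \eqref{FS}. The second one follows from $\psi(r,z)=\int_0^r r'u_z(r',z)\,dr'$, and the third one then follows from \eqref{en}. To get \eqref{wloc}, apply \eqref{FS} to $\rho\mathbf 1_{|z'-z|<R}$ and \eqref{G2} to the rest of $\rho$.
\end{proof}

\section{Almost monotonicity and local balance laws}

Let $\omega$ be one of the solutions of Proposition \ref{wp}, and write $\omega'=\omega(t,x')$. We introduce the densities of impulse, of energy and of dissipation
\[
p=\pi r^2\omega,\qquad e=\pi\psi\omega,\qquad \sigma=2\pi\nu r\omega^2,
\]
as well as the fluxes
\begin{align}
q&=\pi\omega\int_\Pi\sqrt{rr'}\Bigl[\frac g2+3h\frac{(z-z')^2}{d^2}\Bigr]\omega'\,dx',\label{defq}\\
f&=\pi\omega\,u\cdot\int_\Pi\bigl[Ge_z-(z-z')\nabla_xG\bigr]\omega'\,dx'.\label{deff}
\end{align}
With $w=w(t,z)$ as in Lemma \ref{loc}, we infer from \eqref{gh}, \eqref{G1} and \eqref{psi} that
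\begin{equation}\label{ptw}
\begin{gathered}
\tfrac12e\le q\le5e,\qquad 0\le e\le\tfrac12wp,\\
|f|\le Cw\,(\sqrt r+r^2)\,\omega,\qquad 0\le\sigma\le2\nu Mp .
\end{gathered}
\end{equation}

\begin{lemma}\label{balance}
Let $0\le\nu\le1$ and let $\chi\in C^2(\R)$ with $\chi'$ and $\chi''$ bounded. Then, for almost every $t>0$,
\begin{align}
\Bigl|\frac d{dt}\int_\Pi\chi(z)p-\int_\Pi\chi'(z)q\Bigr|&\le C\|\chi''\|_\infty,\label{balp}\\
\Bigl|\frac d{dt}\int_\Pi\chi(z)e-\int_\Pi\chi'(z)f+\int_\Pi\chi(z)\sigma\Bigr|&\le C\bigl(\|\chi''\|_\infty+\nu\|\chi'\|_\infty\bigr),\label{bale}
\end{align}
the differentiated quantities being locally absolutely continuous.
\end{lemma}

\begin{proof}
For $\nu>0$ one can differentiate directly. For $\nu=0$ one writes the integrals in Lagrangian variables. Distinct particles never meet and never reach the axis, and $\iint|\nabla_xG|\omega\omega'$ is locally bounded in time by \eqref{G1}. The computations below are thus justified by Fubini's theorem.

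We start with the transport terms. For the impulse, \eqref{BS} gives $u\cdot\nabla(r^2\chi)=r\chi'\partial_r\psi-2\chi\partial_z\psi$. By \eqref{gradG}, the contribution of the transport to $\frac d{dt}\int\chi p$ is therefore
\[
\pi\iint\omega\omega'\sqrt{rr'}\Bigl\{\chi'(z)\frac g2+\frac h{d^2}\Bigl[\chi'(z)(z-z')^2-\chi'(z)(r^2-r'^2)+4\chi(z)(z-z')\Bigr]\Bigr\}.
\]
By symmetry in $(x,x')$, the last two terms in the square brackets can be replaced by
\[
-\tfrac12\bigl(\chi'(z)-\chi'(z')\bigr)(r^2-r'^2)+2\bigl(\chi(z)-\chi(z')\bigr)(z-z').
\]
This expression differs from $2\chi'(z)(z-z')^2$ by at most $\|\chi''\|_\infty d^2(r+r'+d)$. We thus obtain $\int\chi'q$, up to an error bounded by
\[
\pi\|\chi''\|_\infty\iint\omega\omega'\sqrt{rr'}\,h\,(r+r'+d)\lesssim\|\chi''\|_\infty\iint\omega\omega'(r^2+r'^2)\le C\|\chi''\|_\infty .
\]
Here we used that $d=\sqrt{srr'}$ and that $h$ and $\sqrt s\,h$ are bounded.

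For the energy, we write $\int\chi e=\pi\iint\chi(z)G\omega\omega'$. By the symmetry of $G$, the transport contributes
\[
\pi\iint\omega\omega'\Bigl[\chi'(z)u_z(x)G+\bigl(\chi(z')+\chi(z)\bigr)u(x)\cdot\nabla_xG\Bigr].
\]
Now $\int u(x)\cdot\nabla_xG\,\omega'\,dx'=u\cdot\nabla\psi=0$, so that $\chi(z')+\chi(z)$ may be replaced by $\chi(z')-\chi(z)$. This difference equals $-\chi'(z)(z-z')$ up to $\|\chi''\|_\infty d^2$. We obtain $\int\chi'f$, with an error that is at most $C\|\chi''\|_\infty\iint rr'\omega\omega'\le C\|\chi''\|_\infty$ by \eqref{G1} and \eqref{psi}.

It remains to treat the viscous terms. The adjoint of $L$ for the measure $dx$ is $L^*=\partial_r^2-r^{-1}\partial_r+\partial_z^2$. It satisfies $L^*(r^2\chi)=r^2\chi''$ and $L^*\psi=-r\omega$. No boundary term appears on the axis, since the test functions are $O(r^2)$ there. The viscous contribution to \eqref{balp} is thus $\nu\int\chi''p$. If $\psi_\chi$ denotes the stream function of $\chi\omega$, the contribution to \eqref{bale} is
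\[
\pi\nu\int_\Pi\omega\,L^*(\chi\psi+\psi_\chi)=-\int_\Pi\chi\sigma+\pi\nu\int_\Pi\omega\,(2\chi'\partial_z\psi+\chi''\psi).
\]
We conclude with $|\partial_z\psi|\le Cr$ and $\psi\le Cr^2$.
\end{proof}

Taking $\chi=1$ in \eqref{bale} and using \eqref{ptw}, we find
\begin{equation}\label{loss}
E-2\nu MIt\le\tfrac12\|u^\nu(t)\|_{L^2}^2\le E .
\end{equation}
The next lemma shows that, at large scales, $e$ can be identified with the kinetic energy density $k=\pi r|u|^2=\pi|\nabla\psi|^2/r$.

\begin{lemma}\label{ke}
For every bounded Lipschitz function $\chi$, $\ \bigl|\int_\Pi\chi(z)(k-e)\bigr|\le C\|\chi'\|_\infty$.
\end{lemma}

\begin{proof}
An integration by parts gives $\int\chi(k-e)=-\pi\int\chi'\psi\,\partial_z\psi/r$. By \eqref{en} and \eqref{psi}, it suffices to bound $\psi$ in $L^2(dx/r)$. By scaling, $\int G(x,x')^2\,dx/r=r'\int g(s)^2dx=c\,r'^3$, and $c$ is finite by \eqref{gh}. Minkowski's inequality then yields $\|\psi\|_{L^2(dx/r)}\lesssim\int r^{3/2}\omega\le C$.
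\end{proof}

\section{The asymptotic object at the scale $z\sim t$}

Throughout this section we fix sequences such that
\begin{equation}\label{seq}
t_n\to+\infty,\qquad\nu_n\ge0,\qquad A=\sup_n\nu_nt_n<+\infty .
\end{equation}
In particular $\nu_n\to0$. Let $a$ be one of the densities $\omega,p,e,k,q,f,\sigma$ associated with $u^{\nu_n}$. We define a measure $a_n(t)$ on $\R$ by
\[
\langle a_n(t),\chi\rangle=\int_\Pi\chi(z/t_n)\,a(t_nt,x)\,dx .
\]
By Lemma \ref{balance}, for each fixed $\chi$ and uniformly in $t$,
\begin{equation}\label{resc}
\begin{aligned}
\frac d{dt}\langle p_n,\chi\rangle&=\langle q_n,\chi'\rangle+O\bigl(\|\chi''\|_\infty/t_n\bigr),\\
\frac d{dt}\langle e_n,\chi\rangle&=\langle f_n,\chi'\rangle-\langle t_n\sigma_n,\chi\rangle+o(1).
\end{aligned}
\end{equation}
According to \eqref{ptw}, all the measures in \eqref{resc} have uniformly bounded total variation.

Let $\chi\ge0$ be smooth, equal to $0$ on $[-1,1]$ and to $1$ outside $[-2,2]$. Using $\chi(\cdot/R)$ in the first equation, we see that $p_n(t)(\{|z|>2R\})\le Ct/R$ for $R\ge1$ and $n$ large. Hence $p_n(t)$ and $e_n(t)\le Cp_n(t)$ are tight, locally uniformly in $t$.

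By the Arzel\`a-Ascoli theorem we may thus assume that, for every $t\ge0$,
\begin{equation}\label{cv}
p_n(t)\rightharpoonup\cP_t,\qquad e_n(t)\rightharpoonup\cE_t .
\end{equation}
The convergence holds against bounded continuous functions, locally uniformly in $t$, and the limits are weakly continuous in $t$. Moreover $\cE_0=E\delta_0$. We set $\cP=\cP_t\,dt$ and $\cE=\cE_t\,dt$. We may also assume that
\[
\omega_n\,dt\rightharpoonup\mu,\qquad q_n\,dt\rightharpoonup\cQ,\qquad f_n\,dt\rightharpoonup\cF,\qquad t_n\sigma_n\,dt\rightharpoonup\cD
\]
as Radon measures on $S=\,]0,+\infty[\,\times\R$. All these limits are finite on $]0,T[\,\times\R$ for every $T$. Passing to the limit in \eqref{resc} and \eqref{ptw}, we get
\begin{gather}
\partial_t\cP+\partial_z\cQ=0,\qquad\partial_t\cE+\partial_z\cF=-\cD,\label{lim}\\
\tfrac12\cE\le\cQ\le5\cE\le C\cP,\qquad0\le\cD\le2AM\cP .\label{ineq}
\end{gather}
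By truncation and weak continuity, \eqref{lim} can be tested on $[0,T]\times\R$ against any bounded $C^1$ function with bounded derivatives.

Finally, for every $\delta>0$, \eqref{ptw} gives $|f|\le\delta\omega+C_\delta\,p$. Thus $|\cF|\le\delta\mu+C_\delta\cP$, and since $\delta$ is arbitrary,
\begin{equation}\label{ac}
|\cF|\ll\cP .
\end{equation}

We first show that a diffuse vorticity neither stores nor carries energy.

\begin{lemma}\label{atoms}
The measures $\cE$ and $|\cF|$ are concentrated on the set
\[
\cA=\{(t,z)\in S\ :\ \cP_t(\{z\})>0\},
\]
which is a Borel set of Lebesgue measure zero.
\end{lemma}

\begin{proof}
The function $(t,z)\mapsto\cP_t(\{z\})$ is upper semicontinuous, so $\cA$ is a Borel set. Its sections at fixed $t$ are at most countable, so it has measure zero.

Fix $\eta>0$ and $(t_0,z_0)\in S\setminus\cA$. There is a continuous function $\chi$ with values in $[0,1]$, equal to $1$ near $z_0$, such that $\langle\cP_{t_0},\chi\rangle<\eta$. By \eqref{cv} there exists $\delta>0$ such that, for $n$ large,
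\[
p_n(t)\bigl([z_0-2\delta,z_0+2\delta]\bigr)<\eta\qquad\text{whenever }|t-t_0|<\delta .
\]
Estimate \eqref{wloc} with $l=2$ and $R=\delta t_n$ then gives
\[
w(t_nt,t_nz)\le C\eta^{1/4}+C(\delta t_n)^{-2}\qquad\text{for }|t-t_0|<\delta,\ |z-z_0|<\delta .
\]
By \eqref{ptw} we have $e+|f|\le Cw(\omega+p)$. Therefore
\[
\cE+|\cF|\le C\eta^{1/4}(\mu+\cP)
\]
on a neighborhood of $(t_0,z_0)$. Countably many such neighborhoods cover $S\setminus\cA$, so this inequality holds on $S\setminus\cA$. It remains to let $\eta\to0$.
\end{proof}

We now use Alberti's theorem \cite{A}: \emph{if $\Phi\in BV_{loc}(S;\R^2)$ and $D^s\Phi$ is the part of $D\Phi$ that is singular with respect to the Lebesgue measure, then the matrix $dD^s\Phi/d|D^s\Phi|$ has rank one $|D^s\Phi|$-almost everywhere.}

\begin{proposition}\label{velocity}
There exists a bounded Borel function $v$ on $S$, positive $\cE$-almost everywhere, such that
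\begin{equation}\label{key}
\cF=v\,\cE\qquad\text{and}\qquad\frac1v\,\cE\le2\cP .
\end{equation}
\end{proposition}

\begin{proof}
By \eqref{ineq} and \eqref{ac} we can write
\[
\cQ=v\cP,\qquad\cE=\alpha\cP,\qquad\cF=\beta\cP,\qquad\text{with}\quad0\le\alpha/2\le v\le C .
\]
In particular $v>0$ where $\alpha>0$, and the inequality in \eqref{key} holds. It remains to prove that $\beta=v\alpha$ $\cP$-almost everywhere. Outside $\cA$ both sides vanish by Lemma \ref{atoms}.

To treat $\cA$, consider the bounded map
\[
\Phi(t,z)=\Bigl(\cP_t(]-\infty,z]),\ \cE_t(]-\infty,z])\Bigr).
\]
By \eqref{ineq} we have $\cD=\cD_t\,dt$ with $0\le\cD_t\le2AM\cP_t$, so that $b(t,z)=\cD_t(]-\infty,z])$ is a bounded function. We test \eqref{lim} against $\int_z^{+\infty}\varphi(t,y)\,dy$, with $\varphi\in C_c^\infty(S)$, and find
\[
\partial_t\Phi=(-\cQ,\,-\cF-b\,dt\,dz),\qquad\partial_z\Phi=(\cP,\cE).
\]
Thus $\Phi\in BV_{loc}(S;\R^2)$. Since $\cA$ has Lebesgue measure zero,
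\[
\mathbf 1_\cA\,D^s\Phi=\begin{pmatrix}-v&1\\-\beta&\alpha\end{pmatrix}\mathbf 1_\cA\,\cP .
\]
One entry of this matrix equals $1$, so $|D^s\Phi|$ and $\cP$ have the same null sets in $\cA$. By Alberti's theorem, the determinant $\beta-v\alpha$ vanishes $\cP$-almost everywhere on $\cA$.
\end{proof}

\begin{proposition}\label{limrule}
The measure $\cE_1$ is concentrated on $]0,+\infty[$, and
\[
\int_{]0,+\infty[}\frac{d\cE_1(z)}z\le2I .
\]
\end{proposition}

\begin{proof}
Let $\varphi\ge0$ be bounded and $C^1$ on $[0,T]\times\R$, with bounded derivatives. Since $\cD\ge0$, \eqref{lim} and \eqref{key} give
\begin{equation}\label{weak}
\langle\cE_T,\varphi(T)\rangle\le E\,\varphi(0,0)+\int_{]0,T[\times\R}(\partial_t\varphi+v\,\partial_z\varphi)\,d\cE .
\end{equation}
First take $\varphi=\varphi(z)$ non increasing, positive for $z<0$ and zero for $z\ge0$. As $v\ge0$, we obtain $\cE_T(]-\infty,0[)=0$ for all $T$.

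Next take $T=1$ and $\varphi=t^2/(z+\eps)$ for $z\ge0$, with any admissible extension to $z<0$. Setting $y=t/(z+\eps)$, we have $\cE$-almost everywhere
\[
\partial_t\varphi+v\,\partial_z\varphi=2y-vy^2\le\frac1v .
\]
Hence \eqref{weak} and \eqref{key} lead to
\[
\int_{[0,+\infty[}\frac{d\cE_1(z)}{z+\eps}\le2\,\cP(]0,1[\,\times\R)\le2I .
\]
The result follows by monotone convergence as $\eps\to0$.
\end{proof}

\section{Scattering results}

\subsection{Ballistic propagation of the energy}

\begin{proof}[Proof of \eqref{rule}]
Set $\chi_\eps(z)=1/(\eps+z_+)$, which is bounded and Lipschitz. Choose $t_n\to+\infty$ and $\nu_n\ge0$ along which the upper limit in \eqref{rule} is attained. Up to a subsequence, either $\nu_nt_n\to+\infty$ or \eqref{seq} holds.

In the first case, \eqref{nash}, \eqref{FS} and \eqref{psi} show that $u^{\nu_n}(t_n)\to0$ in $L^\infty\cap L^2$, and there is nothing to prove. In the second case, Lemma \ref{ke}, \eqref{cv} and Proposition \ref{limrule} give
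\[
\langle k_n(1),\chi_\eps\rangle=\langle e_n(1),\chi_\eps\rangle+o(1)\longrightarrow\langle\cE_1,\chi_\eps\rangle\le2I .\qedhere
\]
\end{proof}

\begin{proof}[Proof of Corollary \ref{wake}]
On $\{z<ct\}$ the weight in \eqref{rule} is at least $1/(\eps+c)$. Letting $\eps\to0$ gives \eqref{cheb}, and the decay in $L^2$ follows by letting $c\to0$.

Suppose that $|u^{\nu_n}(t_n,r_n,z_n)|\ge\eta>0$, with $t_n\to+\infty$ and $z_n<\zeta(t_n)$. By \eqref{wloc} with $l=0$, there are $R$ and $m>0$, independent of $n$, such that the slab $\{|z-z_n|<R\}$ carries a circulation at least $2m$. Since the vorticity belongs to $Y$, for a fixed small $\delta>0$ the rectangle
\[
B_n=\{\delta<r<1/\delta,\ |z-z_n|<R\}
\]
carries a circulation at least $m$. On $B_n\times B_n$ the kernel $G$ is bounded below by some $\gamma>0$ independent of $n$, so that $\int_{B_n}e\ge\pi\gamma m^2$. Lemma \ref{ke} and \eqref{rule} then give $\pi\gamma m^2/\eps\le2I$ for every $\eps>0$, which is absurd.
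\end{proof}

\subsection{Decomposition into travelling vortices}

\begin{proof}[Proof of Theorem \ref{scat}]
Let $\rho_n\in Y$ be the vorticity of $u^{\nu_n}(t_n)$. Any sequence of translates $\rho_n(r,z+y_n)$ has a subsequence that converges, weakly-$*$ in $L^\infty$ on bounded sets, to some $\Omega\in Y$. The integrals over bounded intervals of $z$ converge too, because $\int_{r>R}\rho_n\le I/(\pi R^2)$.

\smallskip\noindent
{\it Step 1. Extraction of the profiles.} Suppose that $z_1^n,\dots,z_N^n$ have been chosen, with $N\ge0$. Let $m_N$ be the supremum of $\int_{|z|<1}\Omega$ over all the limits $\Omega$ as above for which $|y_n-z_j^n|\to+\infty$ for every $j\le N$. If $m_N=0$ we stop. Otherwise we pass to a subsequence and select $z_{N+1}^n=y_n$ with a limit $\Omega_{N+1}$ such that $\int_{|z|<1}\Omega_{N+1}\ge m_N/2$.

Since $\sum_j\int\Omega_j\le\Gamma$, either the process stops or $m_N\to0$. We take a diagonal subsequence along which, in addition, $z_j^n/t_n\to c_j\in[-\infty,+\infty]$ for each $j$. We set $U_j=u[\Omega_j]$.

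\smallskip\noindent
{\it Step 2. Proof of \eqref{dec}.} Fix $N$, and let $B_R=\{r<R,\ |z|<R\}$. For $n$ large we write
\[
\rho_n=\sum_{j\le N}\rho_{n,j}+\tilde\rho_n,\qquad\rho_{n,j}=\rho_n\mathbf 1_{B_R+z_j^ne_z},\qquad\tilde\rho_n\in Y .
\]
The kernel $G$ belongs to $L^2(B_R\times B_R)$. By \eqref{en} and weak convergence, $u[\rho_{n,j}](\cdot+z_j^ne_z)$ thus converges in $L^2(\R^3)$ to $u[\Omega_j\mathbf 1_{B_R}]$. By \eqref{FS} and \eqref{psi}, this last field tends to $U_j$ in $L^2(\R^3)$ as $R\to+\infty$.

To estimate the remainder, let $(y_n)$ be any sequence. Up to extraction, either $|y_n-z_j^n|\to+\infty$ for all $j\le N$, or $y_n-z_j^n$ is bounded for one such $j$. Consequently
\[
\limsup_{n\to+\infty}\ \sup_{y\in\R}\int_{|z-y|<1}\tilde\rho_n\le\tau:=m_N+\sum_{j\le N}\int_{\Pi\setminus B_R}\Omega_j .
\]
By Lemma \ref{loc}, for every $R'\ge1$,
\[
\limsup_{n\to+\infty}\|u[\tilde\rho_n]\|_{L^2}^2\le C(R'\tau)^{1/4}+CR'^{-2}.
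\]
We let $R\to+\infty$, then $N\to+\infty$ (or we take the last $N$ if the process stops), and finally $R'\to+\infty$. This proves \eqref{dec}.

\smallskip\noindent
{\it Step 3. Energies and speeds.} Since $\nu_nt_n\to0$, \eqref{loss} shows that the energy of $u^{\nu_n}(t_n)$ tends to $E$. The translates in \eqref{dec} are asymptotically orthogonal, so $\sum_jE_j=E$.

For the same reason, $k_n(1)$ converges to $\sum_jE_j\delta_{c_j}$ as a measure on $[-\infty,+\infty]$. On the other hand, after a further extraction, Lemma \ref{ke} and \eqref{cv} show that it converges to $\cE_1$. Each $E_j$ is positive. Proposition \ref{limrule} therefore gives $0<c_j<+\infty$ and $\sum_jE_j/c_j\le2I$.
\end{proof}

\section{Appendix: Optimality of the constant}

We complete here the proof of Theorem \ref{main}. Fraenkel \cite{F} constructed, for all small $a>0$, a travelling wave $\omega_a(r,z-W_at)$ of the Euler equations with the following properties: $\omega_a$ is bounded and non negative, has circulation $1$, and is supported in a disc of radius $O(a)$ centered at $(1,0)$. In particular it satisfies Hypothesis \ref{hyp}.

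Let $E_a$ and $I_a$ be its energy and its impulse. Since $g(s)\to+\infty$ as $s\to0$, \eqref{en} shows that $E_a\to+\infty$ as $a\to0$. For $\chi(z)=z$, \eqref{balp} is an exact identity, namely the classical formula for the center of the impulse. It reads $W_aI_a=\int_\Pi q$. As $h$ is bounded, \eqref{defq} gives
\[
\frac{E_a}2\le W_aI_a\le\frac{E_a}2+O(1),
\]
with a remainder that is uniform in $a$. Hence $W_a>0$ and $E_a/(W_aI_a)\to2$.

For this solution, with $\nu=0$, the weighted energy in \eqref{rule} tends to $E_a/(\eps+W_a)$ as $t\to+\infty$. Given $\kappa<2$, this limit exceeds $\kappa I_a$ when $a$ and then $\eps$ are small enough. \qed

\end{document}
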